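\documentclass[english]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Disk}{\mathsf{Disk}}
\newcommand{\hDisk}{\widehat{\mathsf{Disk}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
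\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}

\title{Factorization homology over finite fields detects exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We determine when two closed manifolds have isomorphic factorization homology groups with coefficients in every little disks algebra in chain complexes over $\Fp$.
  This happens exactly when their right modules over the little disks operad have equivalent $p$-profinite completions.
  Moreover, each closed manifold is singled out, up to this equivalence, by the factorization homology of one algebra in one degree.
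  As an application, we show that factorization homology over finite fields is a complete invariant of homotopy spheres of even dimension at least six.
  We also show that the homotopy invariance theorem known over the reals for simply connected parallelized manifolds fails in every positive characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

Factorization homology~\cite{AF,HA} assigns an object $\int_M A$ to an $n$-manifold $M$ and an algebra $A$ over the little $n$-disks operad.
It generalizes Hochschild homology, which is the case of the circle, and it describes the global observables of a topological field theory.
The manifold enters only through its right module $\Disk_M$, which consists of the spaces of embeddings of finitely many disks into $M$.
With coefficients in spaces, factorization homology sees the configuration spaces of $M$.
By a theorem of Longoni--Salvatore~\cite{LS}, these are not homotopy invariants of closed manifolds.

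In most applications $A$ is an algebra in chain complexes, and one would like to know how much the groups $H_*(\int_M A)$ remember about $M$.
The known computations suggest that they remember little.
For closed parallelized manifolds, they depend only on the homotopy type if $A$ is commutative~\cite{AF}, free~\cite{AK}, or the enveloping algebra of a Lie algebra~\cite{Knudsen} (see also Malin~\cite{Malin}).
Over the reals, the models of Idrissi~\cite{IdrissiLS} and Campos--Willwacher~\cite{CW} show that this holds for every algebra, as long as $M$ is simply connected and of dimension at least four.
Idrissi~\cite{Idrissi} combined his model with curved Koszul duality to treat symplectic Poisson $n$-algebras.
He found a one-dimensional answer for every such $M$, as Markarian~\cite{Markarian} had for Weyl $n$-algebras.

The right module $\Disk_M$ itself is a much finer invariant.
It is the input of embedding calculus~\cite{BW}, and Knudsen--Kupers~\cite{KnK} showed that it can distinguish exotic spheres.
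Krannich--Kupers studied how far it is from determining $M$ and its diffeomorphisms~\cite{KK1}, and which homotopy spheres its truncations distinguish~\cite{KK2}.
However, two steps separate $\Disk_M$ from the groups $H_*(\int_M A)$.
One first replaces spaces by chain complexes, and forgets their diagonals.
One then replaces the resulting linear right module by the homology groups that it produces, and forgets all maps between them.

Our goal is to prove that, in characteristic $p$, these two steps lose nothing more than $p$-completion does.
In the following statement, the manifolds are smooth of dimension $n \ge 2$.
Either they are parallelized and the algebras are $E_n$-algebras, or they are oriented and the algebras are over the operad of little disks with rotations.

\begin{theorem}[Theorem~\ref{thm:main}]
  \label{thm:intro-main}
  Let $p$ be a prime and let $M$, $N$ be closed connected manifolds.
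  The following conditions are equivalent:
  \begin{enumerate}[label=(\roman*), nosep]
    \item for every algebra $A$ in chain complexes over $\Fp$, the graded vector spaces $H_*(\int_M A)$ and $H_*(\int_N A)$ are isomorphic;
    \item the linear right modules $C_*(\Disk_M;\Fp)$ and $C_*(\Disk_N;\Fp)$ are equivalent;
    \item the right modules $\Disk_M$ and $\Disk_N$ have equivalent $p$-profinite completions.
  \end{enumerate}
  There is an algebra $A_N$, depending only on $N$ and $p$, such that these conditions hold if and only if $H_{-1}(\int_M A_N) \neq 0$.
\end{theorem}

If the equivalence in (ii) were required to preserve the diagonals, then the passage to (iii) would be close to Mandell's theorem~\cite{Mandell}.
We make no such assumption, and the isomorphisms in (i) need not even be natural.
For simply connected manifolds, it follows that coefficients in $p$-complete spectra distinguish no more manifolds than coefficients over $\Fp$ (Corollary~\ref{cor:spectra}).

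Our main application concerns smooth structures.
Recall that a homotopy $n$-sphere has a Kervaire--Milnor class in the cokernel of $J \colon \pi_n \SO \to \pi_n \Sph$.

\begin{theorem}[Theorems~\ref{thm:spheres} and~\ref{thm:framed}]
  \leavevmode
  \begin{enumerate}[label=(\alph*), nosep]
    \item For $n \ge 5$, the factorization homology groups of an oriented homotopy $n$-sphere over $\Fp$ determine the $p$-primary part of its Kervaire--Milnor class.
      If $n$ is even, then these groups, for all $p$ together, determine it up to orientation-preserving diffeomorphism.
    \item For $n \ge 3$, the factorization homology groups of a closed simply connected parallelized $n$-manifold over $\Fp$ determine its framed bordism class in $\pi_n \Sph \otimes \Z_p$.
    \item For every $p$, there are two homeomorphic, closed, simply connected, parallelizable manifolds whose factorization homology groups over $\Fp$ differ, whichever parallelizations are chosen.
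  \end{enumerate}
\end{theorem}

For instance, there is an algebra over $\mathbb{F}_2$ whose factorization homology in degree $-1$ is zero on $S^8$ and nonzero on the exotic $8$-sphere.
We know of no earlier algebra in chain complexes whose factorization homology separates two homotopy spheres.
The manifolds in (c) have homeomorphic configuration spaces, so there is no conflict with the homotopy invariance conjecture for these spaces (see e.g.~\cite{CH}).
What differs is the action of the operad.

The proof of Theorem~\ref{thm:intro-main} uses positive characteristic twice.
First, a certain colimit of factorization homologies of $M$ computes the cochains on a space of natural transformations from $\int_M$ to $\int_N$.
This extends to diagrams the convergence of the Eilenberg--Moore and Anderson spectral sequences for $p$-finite spaces~\cite{Anderson,Dwyer,DAG}.
It shows that the vanishing of one homology class decides whether there is a $p$-profinite morphism $\Disk_M \to \Disk_N$.
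Second, a perfect ring behaves like the ground ring for factorization homology of connected manifolds.
We use this to encode a whole diagram of algebras in a single algebra.
The rings that appear are familiar from almost mathematics~\cite{GR}, and the last step is a telescope of tensor powers, as in the theory of nilpotence~\cite{HS}.
The algebra $A_N$ that comes out is very large, and we do not know whether a finitely generated one would suffice.

\paragraph{Outline}

Section~\ref{sec:background} contains only known material on factorization homology, $p$-profinite spaces, and perfect rings.
In Section~\ref{sec:morphisms}, we construct a homology class that detects morphisms of completed right modules, and we show that such morphisms between closed manifolds are equivalences.
In Section~\ref{sec:algebra}, we build the algebra $A_N$ and prove the main theorem.
In Section~\ref{sec:application}, we recover the Pontryagin--Thom collapse from the completed right module and deduce the results on exotic spheres.

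\section{Conventions and recollections}
\label{sec:background}

We fix a prime $p$ and an integer $n \ge 2$.
All categories are $\infty$-categories, and all limits, colimits, and tensor products are derived.
We write $\cS$ for the category of spaces and $\Mod_K$ for that of chain complexes over a commutative ring $K$.
Chains, cochains, and tensor products without a subscript are taken over $\Fp$, and $V^\vee$ is the $\Fp$-linear dual of $V$.
A complex is connective if it has no homology in negative degrees.
A space is of finite type if its mod $p$ homology is finite-dimensional in each degree.
Connected spaces are nonempty.

Let $X \colon \cC \to \Mod_K$ and $Q \colon \cC^\op \to \Mod_K$ be functors on a small category.
We denote by $X \otimes_\cC Q$ the coend of $X(c) \otimes_K Q(c)$.
Two classes $z \in H_0 X(c)$ and $\phi \in H_0 Q(c)$ define a class $[z,\phi] \in H_0(X \otimes_\cC Q)$.
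For $\kappa \in K$ and for a morphism $h$ of $\cC$, we have
\begin{equation}
  \label{eq:coend}
  [\kappa z, \phi] = [z, \kappa\phi], \qquad [h_* z, \phi] = [z, h^*\phi].
\end{equation}

\subsection{Factorization homology}

Let $G$ be either the trivial group or $\SO(n)$.
By a \emph{manifold} we mean a smooth $n$-manifold without boundary, equipped with a $G$-structure, i.e., a parallelization or an orientation.
Let $\cD$ be the category of finite disjoint unions of copies of $\R^n$ and embeddings of $G$-manifolds.
It is the monoidal envelope of an operad $\Disk_n$, with $\Disk_n(1) \simeq G$ and $\Disk_n(2) \simeq S^{n-1} \times G^2$.

An \emph{algebra} is a symmetric monoidal functor $A$ out of $\cD$, and we also write $A$ for its value on $\R^n$.
Commutative algebras are algebras in this sense.
A \emph{right module} is a presheaf $X$ on $\cD$, and $X(r)$ is its value on $r$ disks.
A manifold $M$ defines the right module $\Disk_M$ that sends $U$ to the space of embeddings of $U$ in $M$.
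The space $\Disk_M(r)$ is equivalent to the principal $G^r$-bundle of frames over the configuration space $\Conf_r(M)$.
It is of finite type if $M$ is the interior of a compact manifold.

Factorization homology is the colimit
\begin{equation}
  \int_M A = \colim_{U \in \cD_{/M}} A(U).
\end{equation}
It commutes with symmetric monoidal functors that preserve colimits.
We write $\int_M^K A$ when it is computed in $\Mod_K$, and we drop the superscript for $K = \Fp$.
For an $\Fp$-algebra $K$, it is the coend of $K \otimes C_*(\Disk_M)$ and $A$ over $\cD$.
It thus depends on $M$ only through the linear right module $C_*(\Disk_M)$.

We use the following results of Ayala--Francis~\cite[Sections~3 and~5]{AF} and Lurie~\cite[Section~5.5]{HA}.
\begin{enumerate}[label=(F\arabic*)]
  \item \label{F1} The category $\cD_{/M}$ is sifted.
    Hence $\int_M$ commutes with tensor products of algebras, and in particular with finite products of algebras in spaces.
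  \item \label{F2} If $B$ is commutative, then $\int_M B$ is the tensor of the space $M$ with $B$ in the category of commutative algebras.
    For a free commutative (i.e., $E_\infty$) algebra, we get $\int_M^K \Sym_K(V) \simeq \Sym_K(C_*(M) \otimes V)$.
  \item \label{F3} For $U \in \cD$, let $F(U)$ be the algebra in spaces that corepresents $Y \mapsto Y(U)$.
    It is free on the set $\pi_0 U$, and $F$ is a functor on $\cD^\op$.
    We have
    \[
      \int_M F(U) \simeq \coprod_{m \in \mathbb{N}^{\pi_0 U}} \Disk_M\Bigl(\sum\nolimits_s m_s\Bigr)_{h \prod_s \Sigma_{m_s}}.
    \]
    The tautological map $\Disk_M(U) \to \int_M F(U)$ is natural in $U$, and it is the inclusion of the summand $m = (1,\dots,1)$.
\end{enumerate}

\subsection{Profinite spaces}

A space is $p$-finite if it has finitely many components and finitely many nonzero homotopy groups, all of which are finite $p$-groups.
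The category $\cP$ of \emph{$p$-profinite spaces} is the pro-category of $p$-finite spaces.
For $P = \{P_i\}$ in $\cP$, we set $|P| = \lim P_i \in \cS$ and $C^*(P) = \colim C^*(P_i)$.
The following facts can be found in Lurie~\cite{DAG}, building on~\cite{BK,Dwyer,Mandell,Morel}.
\begin{enumerate}[label=(P\arabic*)]
  \item \label{P1} The category $\cP$ has small limits and colimits.
    The functor $|{-}|$ has a left adjoint $X \mapsto \widehat X$, the $p$-profinite completion, and $C^*(\widehat X) \simeq C^*(X)$.
  \item \label{P2} The functor $C^*$ sends small limits in $\cP$ to colimits of $E_\infty$-algebras over $\Fp$, and it reflects equivalences.
  \item \label{P3} If $H^0(P) \neq 0$, then $|P|$ is nonempty.
  \item \label{P4} Let $X$ be a connected nilpotent space with finitely generated integral homology groups.
    Then $X \to |\widehat X|$ is the usual $p$-completion.
    It is an isomorphism on mod $p$ homology, and if $X$ is simple then $\pi_i |\widehat X| = \pi_i X \otimes \Z_p$.
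\end{enumerate}
Two consequences of \ref{P1} and \ref{P2} will be useful.
Completion preserves finite products of spaces of finite type.
Moreover, given a map from $X$ to a finite set, the fibers of its extension to $\widehat X$ are the completions of its fibers.

We write $\hDisk_M$ for the right module in $\cP$ obtained by completing $\Disk_M$ in each arity.

\subsection{Perfect rings}

A \emph{perfect ring} is an ordinary commutative $\Fp$-algebra whose Frobenius map is bijective.
The monoid algebra of a uniquely $p$-divisible commutative monoid is an example.
The following lemma is a form of the vanishing of the higher Hochschild homology of such rings.

\begin{lemma}
  \label{lem:perfect}
  Let $B$ be a perfect ring and let $M$ be a connected manifold.
  The multiplication map $\int_M B \to B$ is an equivalence.
  For every algebra $A$ in $\Mod_B$, so is the map $\int_M A \to \int_M^B A$.
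\end{lemma}

\begin{proof}
  By \ref{F2}, $\int_M B$ is represented by a simplicial commutative ring whose terms are tensor powers of $B$.
  Its Frobenius map is therefore an isomorphism.
  But the Frobenius map of a simplicial commutative $\Fp$-algebra is zero on homotopy groups of positive degree~\cite[Proposition~11.6]{BS}.
  Hence $\int_M B$ is discrete, and $H_0(\int_M B) = B$ because $M$ is connected.

  The $r$th tensor power of $A$ over $B$ is $A^{\otimes r} \otimes_{B^{\otimes r}} B$.
  Relative tensor products commute with sifted colimits, so \ref{F1} gives $\int_M^B A \simeq (\int_M A) \otimes_{\int_M B} B$.
  This proves the second claim.
\end{proof}

\begin{example}
  \label{exa:Q}
  View the discrete group $\Q$ as an algebra in spaces.
  If $M$ is connected, then $C_*(\int_M \Q)$ is the group algebra $\Fp[x^\Q]$.
  The components of $\int_M \Q$ are thus indexed by $\Q$, and we call this index the \emph{charge}.
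  The component of charge one has homology class $x$.
  We write $\delta \in H^0(\int_M \Q)$ for its indicator function.
\end{example}

\section{Morphisms of completed right modules}
\label{sec:morphisms}

\subsection{Cochains on spaces of natural transformations}

Let $\cC$ be a small category, and consider two functors $L \colon \cC \to \cS$ and $P \colon \cC \to \cP$.
Let $\cC_L$ be the category of pairs $(c,z)$, where $c \in \cC$ and $z \in L(c)$.
We define a $p$-profinite space by
\begin{equation}
  \Omega(L,P) \coloneqq \lim_{(c,z) \in \cC_L} P(c).
\end{equation}
The functor $L$ is the colimit over $\cC_L^\op$ of the corepresentable functors $\Map(c,-)$.
It follows that $|\Omega(L,P)|$ is the space of natural transformations $L \to |P|$.

\begin{proposition}
  \label{prop:cochains}
  Suppose that $\cC$ has finite products and that $L$ preserves them.
  Then the projections $\Omega(L,P) \to P(c)$ induce an equivalence
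  \[
    C_*(L) \otimes_\cC C^*(P) \xrightarrow{\sim} C^*(\Omega(L,P)).
  \]
\end{proposition}

\begin{proof}
  By the above description of $L$, the left-hand side is the colimit of the complexes $C^*(P(c))$ over $\cC_L^\op$.
  Since $L$ preserves finite products, the category $\cC_L$ has finite products, and so $\cC_L^\op$ is sifted.
  Sifted colimits of $E_\infty$-algebras are computed in chain complexes~\cite[Section~3.2.3]{HA}.
  Our colimit is therefore a colimit of $E_\infty$-algebras, and \ref{P2} identifies it with the cochains on the limit.
\end{proof}

Note that the left-hand side involves $L$ only through the diagram of chain complexes $C_*(L)$.
This is the reason why forgetting the diagonals does no harm.

\subsection{The detecting class}
\label{sec:class}

From now on, $\cC$ is a small full subcategory of the category of algebras in spaces.
We choose it so that it is closed under finite products and contains $\Q$ and all the free algebras $F(U)$.
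A manifold $M$ defines a functor
\[
  L_M \colon \cC \to \cS, \qquad Y \mapsto \int_M Y,
\]
which preserves finite products by \ref{F1}.
For connected manifolds $M$ and $N$, Example~\ref{exa:Q} provides a class
\begin{equation}
  e_{M,N} \coloneqq [x,\delta] \in H_0\bigl(C_*(L_M) \otimes_\cC C^*(L_N)\bigr).
\end{equation}

\begin{proposition}
  \label{prop:class}
  If $e_{M,N} \neq 0$, then there is a morphism of right modules $\hDisk_M \to \hDisk_N$.
\end{proposition}

\begin{proof}
  Let $\Omega = \Omega(L_M, \widehat{L}_N)$ and let $z_1 \in L_M(\Q)$ be a point of charge one.
  Under Proposition~\ref{prop:cochains}, the class $e_{M,N}$ is the function
  \[
    \Omega \to \widehat{L}_N(\Q) \xrightarrow{\delta} \{0,1\},
  \]
  where the first map is the projection indexed by $(\Q,z_1)$.
  The fiber of this function over $1$ has $H^0$ equal to $e_{M,N} \cdot H^0(\Omega)$, which is nonzero.
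  By \ref{P3}, this fiber has a point.
  In other words, there is a natural transformation $f \colon L_M \to |\widehat{L}_N|$ such that $\delta(f(z_1)) = 1$.
  It follows that $\delta(f(z)) = 1$ for every $z$ of charge one.

  Let $U \in \cD$.
  For $s \in \pi_0 U$, let $w_s \colon F(U) \to \Q$ send the generator $s$ to $1$ and the other generators to $0$.
  By \ref{F3}, $\Disk_N(U)$ is the union of those components of $L_N(F(U))$ on which all the functions $\delta \circ w_s$ are equal to $1$.
  The same description holds after completion.
  If $z \in \Disk_M(U)$, then $w_s(z)$ has charge one, so
  \[
    \delta(w_s(f(z))) = \delta(f(w_s(z))) = 1.
  \]
  Hence $f$ sends $\Disk_M(U)$ into $|\hDisk_N(U)|$.
  The latter is a union of components of $|\widehat{L}_N(F(U))|$, so $f$ restricts to a morphism of right modules $\Disk_M \to |\hDisk_N|$.
  We conclude by adjunction.
\end{proof}

\subsection{Closed manifolds}

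An embedding between closed connected manifolds of the same dimension is a diffeomorphism.
We now prove the analogous statement for completed right modules.

Let $X$ be a right module in $\cS$ or in $\cP$, and let $r \ge 1$.
We write $\times_i$ for the balanced product over $\Disk_n(1) \simeq G$, acting on the $i$th input of $X(r)$.
There is a commutative square, natural in $X$ and equivariant for $G^{r+1}$:
\begin{equation}
  \label{eq:square}
  \begin{tikzcd}
    \coprod_{i=1}^r X(r) \times_i \Disk_n(2) \ar[r] \ar[d] & X(r+1) \ar[d] \\
    \coprod_{i=1}^r X(r) \times_i \Disk_n(1)^2 \ar[r] & X(r) \times X(1).
  \end{tikzcd}
\end{equation}
The top map inserts two disks into the $i$th one and gives them the labels $i$ and $r+1$.
The right map forgets the last disk in its first component, and all the other disks in its second component.
The left map is defined in the same way from $\Disk_n(2)$.
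The bottom map sends $(y;g,h)$ to $(y \circ_i g,\, y_i \circ h)$, where $y_i \in X(1)$ is obtained from $y$ by keeping only the $i$th disk.

\begin{lemma}
  \label{lem:square}
  For $X = \Disk_M$, the square~\eqref{eq:square} is a pushout.
\end{lemma}

\begin{proof}
  The loci $\{y_{r+1} = y_i\}$ are disjoint closed submanifolds of $\Conf_r(M) \times M$, and their complement is $\Conf_{r+1}(M)$.
  The $i$th locus is a copy of $\Conf_r(M)$, with normal bundle $T_{y_i}M$.
  Therefore $\Conf_r(M) \times M$ is the pushout of $\Conf_{r+1}(M)$ and of these loci along their normal sphere bundles.
  Pulling this pushout back to the bundle of frames at the $r+1$ points gives~\eqref{eq:square}.
\end{proof}

\begin{proposition}
  \label{prop:rigid}
  If $M$ and $N$ are closed and connected, then every morphism $f \colon \hDisk_M \to \hDisk_N$ is an equivalence.
\end{proposition}

\begin{proof}
  Completion preserves colimits, as well as products of spaces of finite type.
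  It thus carries the squares~\eqref{eq:square} of $\Disk_M$ and $\Disk_N$ to those of $\hDisk_M$ and $\hDisk_N$, and $f$ induces a map between the completed squares.
  By \ref{P2}, it is enough to check that $f$ is an isomorphism on cohomology in each arity.
  There is nothing to prove in arity zero.

  Taking homotopy orbits for $G$ in arity one gives a map $\bar f \colon \widehat M \to \widehat N$.
  For $r = 1$, the homotopy orbits of~\eqref{eq:square} under $G^2$ express $M \times M$ as the pushout of $\Conf_2(M)$ and $M$ along the unit tangent bundle $SM$.
  The diagonal class $\Delta_M$ is the image of the Thom class under
  \[
    H^n(M, SM) \cong H^n(M \times M, \Conf_2(M)) \to H^n(M \times M).
  \]
  The Thom class is pulled back from the terminal right module, for which the left column of the square is the universal sphere bundle over $BG$.
  It is therefore preserved by $f$, and we obtain $(\bar f^* \otimes \bar f^*)(\Delta_N) = \Delta_M$.

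  By Poincaré duality, $\Delta_M$ is a nondegenerate element of $H^*(M) \otimes H^*(M)$.
  Hence $\bar f^*$ is surjective.
  In degree $n$ both groups are one-dimensional, so $\bar f^*$ is bijective there.
  Every nonzero class of $N$ has a nonzero multiple of degree $n$, and $\bar f^*$ is multiplicative.
  Thus $\bar f^*$ is injective in all degrees.

  Dualizing $f^*$ in arity one gives a map of connective $C_*(G)$-modules, which we have just seen is an equivalence on homotopy orbits.
  As $G$ is connected, the lowest nonzero homology group of its cone would survive in the homotopy orbits.
  The cone is therefore zero, and $f$ is an equivalence in arity one.

  Finally, suppose that $f$ is an equivalence in arities $1$ and $r$.
  Then it is an equivalence on the three corners of~\eqref{eq:square} other than $X(r+1)$.
  Lemma~\ref{lem:square}, the Mayer--Vietoris sequence, and the five lemma show that it is an isomorphism on cohomology in arity $r+1$.
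\end{proof}

\section{The algebra attached to a manifold}
\label{sec:algebra}

In this section, $N$ is a connected manifold which is the interior of a compact manifold, possibly with boundary.

\subsection{Reduction to the unit}

The class $e_{M,N}$ is represented using one point of $M$.
For our construction, we need a class which comes from the empty manifold instead.
We obtain one by enlarging the ground ring.

Let $K = \Fp[t^\Q]$, which is a perfect ring, and let $\nu \in K^\vee$ be the linear form that extracts the coefficient of $t^0$.
Let $\cE$ be the full subcategory of algebras in $\Mod_K$ spanned by the $K \otimes C_*(Y)$, for $Y \in \cC$.
These algebras are connective, and $K$ is one of them.
We define a functor and a presheaf on $\cE$, both with values in $\Mod_K$, by
\begin{equation}
  I_M(A) \coloneqq \int_M^K A, \qquad Q(A) \coloneqq I_N(A)^\vee.
\end{equation}
For every manifold $M$, including the empty one, we have $I_M(K) = K$.
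We can thus set
\begin{equation}
  u_M \coloneqq [1,\nu] \in H_0(I_M \otimes_\cE Q).
\end{equation}
This class is the image of $u_\emptyset$ under the map induced by $\emptyset \subset M$.

\begin{proposition}
  \label{prop:unit}
  Let $M$ be a connected manifold.
  Then $u_M \neq 0$ if and only if there is a morphism $\hDisk_M \to \hDisk_N$.
\end{proposition}

\begin{proof}
  Suppose that such a morphism exists.
  The spaces $\Disk_N(r)$ are of finite type, so the dual of the induced map on cochains gives a morphism $C_*(\Disk_M) \to C_*(\Disk_N)$ which is the identity in arity zero.
  This yields a natural transformation $I_M \to I_N$ under $I_\emptyset$, which sends $u_M$ to $u_N$.
  Evaluation of linear forms defines a map $I_N \otimes_\cE Q \to \Fp$, and it sends $u_N$ to $\nu(1) = 1$.
  Hence $u_M \neq 0$.

  For the converse, note that $I_M(K \otimes C_*(Y)) = K \otimes C_*(L_M(Y))$.
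  The maps $z \mapsto 1 \otimes z$ and $\phi \mapsto \nu \otimes \phi$ therefore induce a map
  \begin{equation}
    \label{eq:compare}
    C_*(L_M) \otimes_\cC C^*(L_N) \to I_M \otimes_\cE Q.
  \end{equation}
  By Proposition~\ref{prop:class}, it suffices to show that this map sends $e_{M,N}$ to $u_M$.

  Consider the object $R = K[x^\Q]$ of $\cE$.
  By Lemma~\ref{lem:perfect}, we have $I_M(R) = I_N(R) = R$, naturally with respect to maps of perfect $K$-algebras.
  The monomials $x^a t^b$ form a basis of $R$, so $Q(R)$ is the space of all functions $\Q^2 \to \Fp$.
  For a subset $S \subset \Q^2$ with indicator function $1_S$, let us write $\langle S \rangle \coloneqq [x, 1_S]$.
  This is additive for disjoint unions of two subsets, and the image of $e_{M,N}$ under~\eqref{eq:compare} is $\langle \{(1,0)\} \rangle$.

  We now apply the relations~\eqref{eq:coend} to two morphisms of $\cE$.
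  The first one is the map $R \to K$ given by $x^a \mapsto 1$.
  It gives
  \[
    u_M = \langle \Q \times \{0\} \rangle.
  \]
  The second one is the automorphism $\sigma$ of $R$ given by $x^a \mapsto x^a t^a$.
  For every function $\phi$, it gives
  \[
    [x, \sigma^*\phi] = [tx, \phi] = [x, t\phi],
  \]
  where $(\sigma^*\phi)(a,b) = \phi(a,a+b)$ and $(t\phi)(a,b) = \phi(a,b+1)$.
  Hence $\langle \tau(S) \rangle = \langle S \rangle$ for all $S$, where $\tau$ is the bijection $(a,b) \mapsto (a, b+a-1)$.

  We finish with an Eilenberg swindle.
  Let
  \[
    S_0 = \{(a,0) \mid a \neq 1\}, \qquad S = \{(a, m(a-1)) \mid a \neq 1,\ m \in \mathbb{N}\}.
  \]
  Then $S$ is the disjoint union of $S_0$ and $\tau(S)$, so $\langle S_0 \rangle = 0$.
  It follows that $u_M = \langle \{(1,0)\} \rangle$, as required.
\end{proof}

\begin{remark}
  The automorphism $\sigma$ does not preserve the augmentation $x^a \mapsto 1$, and some such failure is necessary.
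  If all the algebras of the diagram were compatibly augmented, then $I_\emptyset \to I_M$ would have a retraction, and the vanishing of $u_M$ could not depend on $M$.
  Our construction thus belongs to the non-augmented setting, for which curved Koszul duality~\cite{Idrissi} was designed.
\end{remark}

\subsection{From a diagram to a single algebra}

The next proposition applies to any diagram of connective algebras in $\Mod_K$.
We state it for the one at hand.

\begin{proposition}
  \label{prop:single}
  There exist a perfect $K$-algebra $B$, a connective algebra $A'$ in $\Mod_B$, and a complex of $B$-modules $Q'$, such that $I_M \otimes_\cE Q$ is a direct summand of $(\int_M^B A') \otimes_B Q'$, naturally in $M$.
\end{proposition}

\begin{proof}
  A coend is a colimit over a twisted arrow category, and every small category receives a cofinal functor from a poset~\cite[Section~4.2.3]{HTT}.
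  We can therefore find a poset $J$, and functors $j \mapsto A_j \in \cE$ and $j \mapsto V_j \in \Mod_K$, such that
  \begin{equation}
    \label{eq:poset}
    I_M \otimes_\cE Q \simeq \colim_{j \in J} \Bigl(\int_M^K A_j\Bigr) \otimes_K V_j
  \end{equation}
  naturally in $M$.
  Let $2^J$ be the poset of all subsets of $J$.
  The functor $J \to 2^J$, $j \mapsto J_{\le j}$, is fully faithful.
  By left Kan extension in connective algebras, we extend $(A_j)$ to a diagram $(A_S)_{S \subset J}$, so that $A_{J_{\le j}} \simeq A_j$.
  We regard this diagram as an algebra $A_\bullet$ in $\Fun(2^J, \Mod_K)$, equipped with the objectwise tensor product.

  Let $\Gamma = \Q^J$, ordered pointwise, and let $\Lambda \subset \Gamma$ be the monoid of nonnegative functions.
  The ring $B = K[\Lambda]$ is perfect.
  By the Rees construction, $\Fun(\Gamma, \Mod_K)$ with the Day convolution is the category of $\Gamma$-graded complexes of $B$-modules, with the tensor product over $B$.
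  We define a colimit-preserving functor
  \[
    \Psi \colon \Fun(2^J, \Mod_K) \to \Fun(\Gamma, \Mod_K), \qquad
    \Psi(X)_\lambda =
    \begin{cases}
      X_{\supp \lambda} & \text{if } \lambda \in \Lambda, \\
      0 & \text{otherwise.}
    \end{cases}
  \]

  We claim that $\Psi$ is symmetric monoidal.
  The objectwise tensor product on $\Fun(2^J, \Mod_K)$ is the Day convolution for the union of subsets, and $\supp \colon \Lambda \to 2^J$ sends sums to unions.
  Restriction along $\supp$ is therefore lax symmetric monoidal.
  Extension by zero from $\Lambda$ to $\Gamma$ is a left Kan extension, and it is symmetric monoidal.
  Hence $\Psi$ is lax symmetric monoidal, and it clearly preserves the unit.
  It remains to check that, for $\lambda \in \Lambda$, the map
  \[
    \colim_{\substack{\mu,\mu' \in \Lambda \\ \mu + \mu' \le \lambda}} X_{\supp \mu} \otimes_K X'_{\supp \mu'} \to X_{\supp \lambda} \otimes_K X'_{\supp \lambda}
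  \]
  is an equivalence.
  Given subsets $S$ and $S'$ of $\supp \lambda$, consider the pairs $(\mu,\mu')$ in the indexing poset such that $S \subset \supp \mu$ and $S' \subset \supp \mu'$.
  They form a subposet which contains $(\lambda/2, \lambda/2)$ and is closed under pointwise minima, so it is weakly contractible.
  By Quillen's Theorem~A, taking supports is a cofinal functor to the poset of pairs of subsets of $\supp \lambda$.
  The latter has a terminal object, which proves the claim.

  Let $A' = \Psi(A_\bullet)$.
  It is connective, and the claim implies that
  \[
    \int_M^B A' \simeq \Psi\Bigl(S \mapsto \int_M^K A_S\Bigr).
  \]
  Let $\chi_j \in \Lambda$ be the indicator function of $J_{\le j}$, and let $B_j$ be the free graded $B$-module on one generator of weight $-\chi_j$.
  For $j \le j'$, multiplication by the monomial of exponent $\chi_{j'} - \chi_j$ defines a map $B_j \to B_{j'}$, and these maps form a functor on $J$.
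  We set
  \[
    Q' \coloneqq \colim_{j \in J} B_j \otimes_K V_j.
  \]
  The part of weight zero of $\Psi(X) \otimes_B B_j$ is $\Psi(X)_{\chi_j} = X_{J_{\le j}}$, naturally in $j$.
  The part of weight zero of $(\int_M^B A') \otimes_B Q'$ is thus the right-hand side of~\eqref{eq:poset}.
  Forgetting the weights gives the result.
\end{proof}

\subsection{Main theorem}

We can now build the algebra.
At this stage, the manifolds need not be closed.

\begin{theorem}
  \label{thm:algebra}
  There is an algebra $A_N$ in chain complexes over $\Fp$ with the following property, for every connected manifold $M$.
  If there is a morphism $\hDisk_M \to \hDisk_N$, then $H_{-1}(\int_M A_N) \neq 0$.
  Otherwise, $\int_M A_N$ is connective.
\end{theorem}

\begin{proof}
  Let $B$, $A'$, $Q'$ be as in Proposition~\ref{prop:single}, and let $C(M) \coloneqq (\int_M^B A') \otimes_B Q'$.
  We have $C(\emptyset) = Q'$, so $u_\emptyset$ defines a class $\nu' \in H_0(Q')$.
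  By naturality, the image of $u_M$ in $H_0(C(M))$ is $1 \otimes \nu'$.
  Since $u_M$ lies in a direct summand, $1 \otimes \nu'$ is nonzero if and only if $u_M$ is.

  We form infinite tensor powers over $\Fp$:
  \[
    B_\infty = \colim_r B^{\otimes r}, \qquad A_\infty = \colim_r (A')^{\otimes r}, \qquad Q_\infty = \colim_r (Q')^{\otimes r}.
  \]
  The transition maps insert the unit in the first two cases, and a cycle representing $\nu'$ in the third one.
  Then $B_\infty$ is a perfect ring, $A_\infty$ is a connective algebra in $\Mod_{B_\infty}$, and $Q_\infty$ is a complex of $B_\infty$-modules.
  Let $W(M) \coloneqq \int_M^{B_\infty} A_\infty$, which is connective.
  Factorization homology and relative tensor products commute with tensor products and filtered colimits, so
  \begin{equation}
    \label{eq:telescope}
    W(M) \otimes_{B_\infty} Q_\infty \simeq \colim_r C(M)^{\otimes r},
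  \end{equation}
  where the transition maps insert $1 \otimes \nu'$.
  If $u_M = 0$, then these maps are zero on homology, and~\eqref{eq:telescope} vanishes.
  If $u_M \neq 0$, then they are injective on homology by the Künneth formula, and~\eqref{eq:telescope} has nonzero $H_0$.

  We define
  \begin{equation}
    A_N \coloneqq A_\infty \otimes_{B_\infty} \Sym_{B_\infty}(\Sigma^{-1} Q_\infty),
  \end{equation}
  and we regard it as an algebra over $\Fp$.
  Since $M$ is connected, Lemma~\ref{lem:perfect} allows us to compute its factorization homology over $B_\infty$.
  Using \ref{F1} and \ref{F2}, we find
  \[
    \int_M A_N \simeq \bigoplus_{r \ge 0} W(M) \otimes_{B_\infty} \Sym^r_{B_\infty}\bigl(C_*(M) \otimes \Sigma^{-1} Q_\infty\bigr).
  \]
  If $u_M = 0$, then every summand with $r \ge 1$ vanishes, because it is the complex of homotopy orbits of a tensor product having~\eqref{eq:telescope} as a factor.
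  What remains is $W(M)$, which is connective.
  If $u_M \neq 0$, then the summand $r = 1$ has nonzero homology in degree $-1$.
  The theorem now follows from Proposition~\ref{prop:unit}.
\end{proof}

\begin{theorem}
  \label{thm:main}
  Let $M$ and $N$ be closed connected manifolds.
  The following conditions are equivalent:
  \begin{enumerate}[label=(\roman*), nosep]
    \item $H_*(\int_M A) \cong H_*(\int_N A)$ for every algebra $A$ in chain complexes over $\Fp$;
    \item $C_*(\Disk_M) \simeq C_*(\Disk_N)$ as right modules in $\Mod_{\Fp}$;
    \item $\hDisk_M \simeq \hDisk_N$ as right modules in $\cP$;
    \item $H_{-1}(\int_M A_N) \neq 0$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Condition (iii) implies (ii) by taking cochains and dualizing, since all the spaces are of finite type.
  Condition (ii) implies (i) by the description of factorization homology as a coend.
  Theorem~\ref{thm:algebra}, applied to the identity of $\hDisk_N$, shows that $H_{-1}(\int_N A_N) \neq 0$.
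  Hence (i) implies (iv).
  If (iv) holds, then Theorem~\ref{thm:algebra} provides a morphism $\hDisk_M \to \hDisk_N$.
  It is an equivalence by Proposition~\ref{prop:rigid}, so (iii) holds.
\end{proof}

\begin{definition}
  Two closed connected manifolds are \emph{$p$-equivalent} if they satisfy the conditions of Theorem~\ref{thm:main}.
\end{definition}

Taking homotopy orbits in (iii), we see in particular that $p$-equivalent manifolds have configuration spaces of the same $p$-profinite homotopy type.

\section{Application: exotic spheres}
\label{sec:application}

\subsection{The Pontryagin--Thom class}

We now assume that $n \ge 3$.
For a $G$-space $Z$, consider the spectrum
\[
  T(Z) \coloneqq (Z_+ \wedge S^{-n})_{hG},
\]
where $S^{-n}$ is the inverse of the sphere of the standard representation.
If $M$ is closed, then $T(\Disk_M(1))$ is the Thom spectrum $M^{-TM}$.
We denote by $c_M \in \pi_0(M^{-TM})$ the Pontryagin--Thom collapse.

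Atiyah duality~\cite{Atiyah,DP} characterizes this class as follows.
Let $\varepsilon \colon M_+ \to \Sph$ be the projection.
Collapsing $M \times M$ onto a tubular neighborhood of the diagonal gives a map $M^{-TM} \wedge M_+ \to M_+$, and its composite with $\varepsilon$ is a perfect pairing $d_M$.
Then $c_M$ is the unique class such that $d_M \circ (c_M \wedge \mathrm{id}) \simeq \varepsilon$.
The idea of reading this duality from the right module is due to Krannich--Kupers~\cite{KK2}.
We need a $p$-complete version of it.

\begin{proposition}
  \label{prop:PT}
  Let $M$ and $N$ be closed, simply connected, and $p$-equivalent, and let $X = |\hDisk_N|$.
  There are morphisms of right modules
  \begin{equation}
    \label{eq:zigzag}
    \Disk_M \to X \leftarrow \Disk_N
  \end{equation}
  which are isomorphisms on mod $p$ homology in each arity.
  The classes $c_M$ and $c_N$ have the same image in $\pi_0\bigl(T(X(1))^\wedge_p\bigr)$.
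\end{proposition}

\begin{proof}
  The configuration spaces of $M$ and $N$ are simply connected, because $n \ge 3$.
  The spaces $\Disk_M(r)$ and $\Disk_N(r)$ are principal bundles over them with connected structure group, hence they are nilpotent.
  The first claim thus follows from \ref{P4} and Theorem~\ref{thm:main}(iii).

  Let $Y$ be any right module in spaces, and write $\bar Y = Y(1)_{hG}$.
  The vertical cofibers of the square~\eqref{eq:square}, for $r = 1$, give $G^2$-equivariant maps
  \[
    (Y(1) \times Y(1))_+ \to \frac{Y(1) \times Y(1)}{Y(2)} \leftarrow Y(1)_+ \wedge_G (S^n \wedge G^2_+).
  \]
  We smash them with $S^{-n}$, on which the first factor of $G^2$ acts, and we take homotopy orbits.
  This yields a diagram of bounded below spectra, natural in $Y$:
  \begin{equation}
    \label{eq:pairing}
    T(Y(1)) \wedge \bar Y_+ \to E(Y) \leftarrow \bar Y_+ \xrightarrow{\varepsilon} \Sph.
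  \end{equation}
  For $Y = \Disk_M$, the backward arrow is an equivalence by Lemma~\ref{lem:square}, and the composite is $d_M$.

  Each term of~\eqref{eq:pairing} is built from $Y$ by products and colimits.
  The morphisms~\eqref{eq:zigzag} therefore induce isomorphisms on the mod $p$ homology of each term, and thus equivalences after $p$-completion.
  Consequently, they identify the $p$-completions of $d_M$ and $d_N$, as well as those of the two maps $\varepsilon$.
  A perfect pairing of finite spectra remains perfect after $p$-completion.
  The completed classes $c_M$ and $c_N$ are then the unique solutions of the same equation, so they agree.
\end{proof}

\begin{corollary}
  \label{cor:spectra}
  Let $M$ and $N$ be closed, simply connected, and $p$-equivalent.
  For every algebra $A$ in spectra, the $p$-completions of $\int_M A$ and $\int_N A$ are naturally equivalent.
\end{corollary}

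\begin{proof}
  The morphisms~\eqref{eq:zigzag} induce $p$-adic equivalences of suspension spectra.
  These are preserved by smash products and colimits, hence by the coend with $A$.
\end{proof}

\subsection{Homotopy spheres}

In this subsection, $G = \SO(n)$ and $n \ge 5$.
We recall the following facts from Kervaire--Milnor~\cite{KM}.
Every oriented homotopy $n$-sphere $\Sigma$ admits a stable framing.
The corresponding bordism class is well defined in the finite group $\coker J_n = \pi_n \Sph / J(\pi_n \SO)$, and we denote it by $[\Sigma]$.
This defines a homomorphism from the group $\Theta_n$ of homotopy spheres to $\coker J_n$.
Its kernel is $bP_{n+1}$, which is zero for even $n$, and its cokernel has order at most two.

\begin{theorem}
  \label{thm:spheres}
  If two oriented homotopy $n$-spheres $\Sigma$ and $\Sigma'$ are $p$-equivalent, then $[\Sigma] = [\Sigma']$ in $\coker J_n \otimes \Z_p$.
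  If they are $p$-equivalent for every $p$, then they differ by an element of $bP_{n+1}$.
  In particular, for even $n$, they are then related by an orientation-preserving diffeomorphism.
\end{theorem}

\begin{proof}
  Let $W \to B\SO$ be the $n$-connected cover, and let $MW$ be the Thom spectrum of the negative of the universal stable bundle on $W$.
  Its lowest cells above the bottom one have dimension $n+1$ and are attached along the $J$-homomorphism, so $\pi_n MW = \coker J_n$.
  Let $Z$ be the fiber of $W \to B\SO$, with its action of $G$.
  It is the $(n-1)$-truncation of $\SO$, and there is a canonical map $T(Z) \to \Sigma^{-n} MW$.

  A stable framing of $\Sigma$ lifts its stable tangent bundle to $W$.
  It thus gives an equivariant map $s \colon \Disk_\Sigma(1) \to Z$, and the image of $s_*(c_\Sigma)$ in $\pi_n MW$ is $[\Sigma]$.
  We define $s'$ from $\Sigma'$ in the same way.

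  Let $Z_p = |\widehat Z|$.
  By \ref{P4}, this space is connected, $\pi_n Z_p = 0$, and $T(Z) \to T(Z_p)$ is a $p$-adic equivalence.
  Equivariant maps $\Disk_\Sigma(1) \to Z_p$ are sections of a fibration over $\Sigma \simeq S^n$ with fiber $Z_p$.
  Any two of them are therefore homotopic.

  Now apply Proposition~\ref{prop:PT} with $X = |\hDisk_{\Sigma'}|$.
  The map $s'$ extends to an equivariant map $X(1) \to Z_p$.
  By the previous paragraph, the restriction of this extension to $\Disk_\Sigma(1)$ is homotopic to the composite of $s$ with $Z \to Z_p$.
  Since $c_\Sigma$ and $c_{\Sigma'}$ agree in $\pi_0(T(X(1))^\wedge_p)$, the classes $s_*(c_\Sigma)$ and $s'_*(c_{\Sigma'})$ agree in $\pi_0(T(Z)^\wedge_p)$.
  Mapping to $MW$ gives the first claim.
  The other two follow from the facts recalled above.
\end{proof}

\begin{example}
  We have $\Theta_8 = \Z/2$.
  Let $\Sigma$ be the exotic $8$-sphere, and let $A_\Sigma$ be the algebra over $\mathbb{F}_2$ given by Theorem~\ref{thm:algebra}.
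  Then $H_{-1}(\int_\Sigma A_\Sigma) \neq 0$, whereas $\int_{S^8} A_\Sigma$ has no homology in negative degrees.
  Similarly, $\Theta_{10} = \Z/6$, and the six oriented homotopy $10$-spheres are separated by algebras over $\mathbb{F}_2$ and $\mathbb{F}_3$.
\end{example}

\subsection{Parallelized manifolds}

We finally turn to the setting of~\cite{Idrissi}, where $G$ is trivial and the algebras are $E_n$-algebras.

\begin{theorem}
  \label{thm:framed}
  \leavevmode
  \begin{enumerate}[label=(\alph*), nosep]
    \item Two closed, simply connected, parallelized manifolds which are $p$-equivalent have the same framed bordism class in $\pi_n \Sph \otimes \Z_p$.
    \item Let $n \ge 7$, and let $\Sigma$ be a homotopy $n$-sphere such that $[\Sigma]$ is nonzero in $\coker J_n \otimes \Z_p$.
      The homeomorphic manifolds $M = S^5 \times S^{n-5}$ and $N = M \mathbin{\#} \Sigma$ are parallelizable, and they are not $p$-equivalent for any choice of parallelizations.
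    \item For every prime $p$, there is a homotopy sphere as in \textup{(b)}.
  \end{enumerate}
\end{theorem}

\begin{proof}
  For trivial $G$, we have $T(Z) = \Sigma^{-n} Z_+$.
  The framed bordism class of a manifold is the image of its Pontryagin--Thom class under the natural map $T(Z) \to \Sigma^{-n} \Sph$.
  Hence (a) follows from Proposition~\ref{prop:PT}.

  Let us prove (b).
  A product of two spheres, one of which has odd dimension, is parallelizable.
  The manifold $N$ is stably parallelizable and homeomorphic to $M$.
  Among closed stably parallelizable manifolds of a given dimension, parallelizability is decided by the Euler characteristic or the mod $2$ semicharacteristic~\cite{BrK}.
  Thus $N$ is parallelizable too.

  Changing a stable framing inside a disk changes its bordism class by an element of the image of $J$.
  The complement of a disk in $M$ is homotopy equivalent to $S^5 \vee S^{n-5}$, and $\pi_5 \SO = 0$.
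  On this complement, every stable framing of $M$ is therefore homotopic to one which extends over $D^6 \times S^{n-5}$.
  It follows that the class of $M$ in $\coker J_n$ is zero for every framing, and that the class of $N$ is $\pm[\Sigma]$ for every framing.
  We conclude by (a).

  For (c), we take the exotic $8$-sphere if $p = 2$.
  If $p$ is odd, then $\coker J_n$ contains the element $\beta_1$ of order $p$ in degree $n = 2p(p-1) - 2$~\cite{Ravenel}.
  This element is realized by a homotopy sphere, since the cokernel of $\Theta_n \to \coker J_n$ has order at most two.
\end{proof}

\begin{remark}
  Over the reals, the manifolds of Theorem~\ref{thm:framed}(b) have the same factorization homology for every algebra, by~\cite{IdrissiLS,CW}.
  The restriction to characteristic zero in these results is therefore essential, and not only a feature of their proofs.
\end{remark}

\begin{remark}
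  The nonzero class found in the proof of Theorem~\ref{thm:algebra} comes from a single disk.
  It is the image of one fixed class in $H_{-1}(A_N)$.
  In the physical language of~\cite{Idrissi}, this class is a local observable whose expected value on a closed connected manifold $M$ is nonzero exactly when $M$ is $p$-equivalent to $N$.
  The symplectic Poisson algebras, whose factorization homology is always one-dimensional, are at the opposite extreme.
\end{remark}

\begin{remark}
  We have not shown that elements of $bP_{n+1}$ are invisible to factorization homology, although the results of~\cite{KK2} point in this direction.
  By Theorem~\ref{thm:main}, this is now a question about the completed right modules alone.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anderson} D.~W. Anderson. A generalization of the Eilenberg--Moore spectral sequence. \emph{Bull. Amer. Math. Soc.} 78 (1972).

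\bibitem{AK} M. Aouina and J.~R. Klein. On the homotopy invariance of configuration spaces. \emph{Algebr. Geom. Topol.} 4 (2004).

\bibitem{Atiyah} M.~F. Atiyah. Thom complexes. \emph{Proc. London Math. Soc.} 11 (1961).

\bibitem{AF} D. Ayala and J. Francis. Factorization homology of topological manifolds. \emph{J. Topol.} 8 (2015).

\bibitem{BS} B. Bhatt and P. Scholze. Projectivity of the Witt vector affine Grassmannian. \emph{Invent. Math.} 209 (2017).

\bibitem{BW} P. Boavida de Brito and M. Weiss. Manifold calculus and homotopy sheaves. \emph{Homology Homotopy Appl.} 15 (2013).

\bibitem{BK} A.~K. Bousfield and D.~M. Kan. \emph{Homotopy limits, completions and localizations}. Lecture Notes in Math. 304. Springer, 1972.

\bibitem{BrK} G.~E. Bredon and A. Kosinski. Vector fields on $\pi$-manifolds. \emph{Ann. of Math.} 84 (1966).

\bibitem{CW} R. Campos and T. Willwacher. A model for configuration spaces of points. \emph{Algebr. Geom. Topol.} 23 (2023). arXiv:1604.02043.

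\bibitem{CH} J. Cirici and G. Horel. On the $\ell$-adic homotopy type of configuration spaces. 2026. arXiv:2606.31949.

\bibitem{DP} A. Dold and D. Puppe. Duality, trace, and transfer. In: \emph{Proceedings of the International Conference on Geometric Topology (Warsaw, 1978)}. PWN, 1980.

\bibitem{Dwyer} W.~G. Dwyer. Strong convergence of the Eilenberg--Moore spectral sequence. \emph{Topology} 13 (1974).

\bibitem{GR} O. Gabber and L. Ramero. \emph{Almost ring theory}. Lecture Notes in Math. 1800. Springer, 2003.

\bibitem{HS} M.~J. Hopkins and J.~H. Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148 (1998).

\bibitem{IdrissiLS} N. Idrissi. The Lambrechts--Stanley model of configuration spaces. \emph{Invent. Math.} 216 (2019).

\bibitem{Idrissi} N. Idrissi. Curved Koszul duality of algebras over unital versions of binary operads. arXiv:1805.01853.

\bibitem{KM} M.~A. Kervaire and J.~W. Milnor. Groups of homotopy spheres I. \emph{Ann. of Math.} 77 (1963).

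\bibitem{Knudsen} B. Knudsen. Higher enveloping algebras. \emph{Geom. Topol.} 22 (2018).

\bibitem{KnK} B. Knudsen and A. Kupers. Embedding calculus and smooth structures. \emph{Geom. Topol.} 28 (2024).

\bibitem{KK1} M. Krannich and A. Kupers. The Disc-structure space. arXiv:2205.01755.

\bibitem{KK2} M. Krannich and A. Kupers. Framed configuration spaces and exotic manifolds. Preprint, 2025.

\bibitem{LS} R. Longoni and P. Salvatore. Configuration spaces are not homotopy invariant. \emph{Topology} 44 (2005).

\bibitem{HTT} J. Lurie. \emph{Higher topos theory}. Ann. of Math. Stud. 170. Princeton University Press, 2009.

\bibitem{DAG} J. Lurie. \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}. 2011.

\bibitem{HA} J. Lurie. \emph{Higher algebra}. 2017.

\bibitem{Malin} C. Malin. The stable embedding tower and operadic structures on configuration spaces. arXiv:2211.12654.

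\bibitem{Mandell} M.~A. Mandell. $E_\infty$ algebras and $p$-adic homotopy theory. \emph{Topology} 40 (2001).

\bibitem{Markarian} N. Markarian. Weyl $n$-algebras. \emph{Comm. Math. Phys.} 350 (2017). arXiv:1504.01931.

\bibitem{Morel} F. Morel. Ensembles simpliciaux profinis et interprétation géométrique du foncteur $T$. \emph{Bull. Soc. Math. France} 124 (1996).

\bibitem{Ravenel} D.~C. Ravenel. \emph{Complex cobordism and stable homotopy groups of spheres}. Academic Press, 1986.

\end{thebibliography}

\end{document}
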